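\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\tp}{\operatorname{top}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title[A character formula for $\mathfrak{gl}(m|n)$]{A Lusztig character formula for the general linear Lie superalgebra}
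\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\kappa$ be an algebraically closed field of characteristic $p$. We determine the characters of all simple and all indecomposable projective restricted modules of $\mathfrak{gl}(m|n)$ over $\kappa$, provided $p$ exceeds a bound depending only on $m$ and $n$. They are given by Kashiwara's canonical basis of a mixed tensor space for $U_q(\widehat{\mathfrak{sl}}_p)$. The weights may be singular and atypical of any degree. As a consequence, we obtain the simple restricted characters of the basic classical Lie superalgebras of type $\mathbf A$, and all simple characters of the supergroup $GL(m|n)$, in large characteristic.
\vskip 5pt
\noindent{\bf 2020 MR Subject Classification} \ \ Primary 17B50, 20G05, Secondary 17B10, 17B37, 20C08
\end{abstract}

\section{introduction}

\subsection{} Let $\g$ be a basic classical Lie superalgebra in characteristic $p$ and $\bu(\g)$ its restricted enveloping algebra. Liu \cite{Liu} used support varieties to show that $\bu(\g)$ is wild apart from a few cases of small rank, and described the simple, projective and indecomposable modules for $\mathfrak{osp}(1|2)$. The cohomological side of this theory has since been developed much further \cite{Dr,DK}. For a wild algebra one does not hope to list the indecomposable modules. The central problem is instead to find the characters of the simple and the projective ones.

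For reductive groups the answer is Lusztig's formula \cite{Lu1}. It holds for large $p$ by work culminating in Andersen--Jantzen--Soergel \cite{AJS}, with an explicit bound due to Fiebig \cite{Fi}. Williamson \cite{Wi} showed that $p$ must indeed be large. For $\mathfrak{gl}(m|n)$ over $\C$, the finite dimensional simple characters were found by Serganova \cite{Se} and Brundan \cite{Br}. Brundan's conjecture for category $\mathcal O$, formulated in terms of canonical bases of a mixed tensor space, was proved in \cite{CLW,BLW}.

Much less is known for $\mathfrak{gl}(m|n)$ in characteristic $p$. Brundan and Kujawa \cite{BKu} used $GL(m|n)$ to prove the Mullineux conjecture. Kujawa \cite{Ku1,Ku2} related its translation functors to crystals for $\widehat{\mathfrak{sl}}_p$ and proved a Steinberg tensor product theorem. Wang and Zhao \cite{WZ} established the Kac--Weisfeiler property. Simple modules of $\mathfrak{sl}(n|1)$ are studied in \cite{Z}, and typical modules in \cite{Sh}. We know of no earlier character formula covering atypical weights for general $m$ and $n$.

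\subsection{} The aim of this paper is to prove such a formula. Let $Z(\lambda)$ be the graded baby Verma modules of $\mathfrak{gl}(m|n)$, and $T(\lambda)$ the indecomposable projective modules, labelled by their highest weights. Consider the tensor product of $m$ copies of the natural level zero module of $U_q(\widehat{\mathfrak{sl}}_p)$ and $n$ copies of its dual. It has a monomial basis $v_\lambda$, and contains Kashiwara's canonical vectors $G(\lambda)=\sum_\mu g_{\mu\lambda}(q)v_\mu$. Our main result, Theorem \ref{main}, states that
\[(T(\lambda):Z(\mu))=g_{\mu\lambda}(1)\qquad\text{for all }\lambda,\mu,\text{ whenever }p>p_0(m,n).\]
This determines the decomposition numbers of $\bu(\mathfrak{gl}(m|n))$ and the simple characters of $GL(m|n)$. For $n=0$ it is a form of Lusztig's formula for $GL_m$, which we do not assume.

We first express the multiplicity of $T(\lambda)$ in a translate of a Steinberg module as the rank modulo $p$ of an integral form on a module over a quiver Hecke algebra. In characteristic zero these algebras are governed by canonical bases. However, the quiver is a cycle with $p$ vertices, so the algebra grows with $p$, and the usual argument of discarding finitely many primes does not apply. The key point is Lemma \ref{finite}: for translation functors made of a bounded number of \emph{runs} around the cycle, the Gram matrices lie in a finite set independent of $p$. A triangularity argument then shows that these functors suffice.

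Several ideas are borrowed. The passage to Hecke algebras is a version of the functor of Arakawa and Suzuki \cite{AS}. Multiplicities are computed by intersection forms as in \cite{AST}, and the deformation is that of \cite{AJS}. Our norm formula is an analogue of Jantzen's formula for translation functors, and the degree of a path imitates that of a tableau in \cite{BKW}. The idea that long arcs of a cyclic quiver can be shortened appears in \cite{Ma,RW}. There the arcs are traversed in one direction, whereas here both directions occur. We make no attempt to optimize $p_0$, and we do not treat the orthosymplectic and exceptional series.

Section 2 collects what we need about restricted modules, canonical bases and quiver Hecke algebras. The formula is proved in Section 3, and the simple characters are deduced in Section 4.

\section{preliminaries}

Throughout, $\kappa$ is an algebraically closed field of characteristic $p>2$. We fix $m\geq1$ and $n\geq0$ and put $K=m+n$. Let $\sigma_j=1$ for $1\le j\leq m$ and $\sigma_j=-1$ for $m<j\le K$. Let $X=\Z^K$, with standard basis $\ve_j$, and write $|\lambda|=\sum_j\lambda_j$. We write $\mu\leq\lambda$ if $|\mu|=|\lambda|$ and $\mu_1+\dots+\mu_j\leq\lambda_1+\dots+\lambda_j$ for all $j$. We call $\lambda$ \emph{dominant} if $\lambda_1\geq\dots\geq\lambda_m$ and $\lambda_{m+1}\geq\dots\geq\lambda_K$.

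\subsection{Restricted modules}
Let $\g=\mathfrak{gl}(m|n)=\n^-\oplus\mathfrak h\oplus\n^+$, with matrix units $e_{jk}$. Let $V$ be the natural module, with basis $e_1,\dots,e_K$. We work with finite dimensional $X$-graded $\bu(\g)$-supermodules in which $e_{jk}$ has weight $\ve_j-\ve_k$. On the weight space $\mu$ the element $e_{jj}$ acts by $\mu_j$, and the parity is $\sum_{j>m}\mu_j$. Up to change of parity on direct summands, these are the $G_1T$-supermodules for $G=GL(m|n)$.

It is convenient to shift all labels by
\[\theta=(1,2,\dots,m\mid 1-m,2-m,\dots,n-m).\]
A vector of weight $\theta+\lambda$ is said to have \emph{shifted weight} $\lambda$. Let $Z(\lambda)$ and $L(\lambda)$ be the baby Verma module and the simple module with highest shifted weight $\lambda$. A vector is \emph{singular} if it is killed by $\n^+$.

The anti-automorphism $e_{jk}\mapsto e_{kj}$ of the associative algebra $\bu(\g)$ defines a duality $M\mapsto M^\vee$ fixing the simple modules, and a notion of contravariant form. The form on $V$ for which the $e_j$ are orthonormal is contravariant. So is the product form on a tensor product of modules with contravariant forms.

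We use the following standard facts, which hold for self-injective graded algebras with a triangular decomposition; see \cite{BT} and \cite[II.11]{Ja}. Projective and injective modules coincide. They have filtrations by baby Verma modules, in which the factors of a maximal weight may be taken to form a direct sum at the bottom. The projective cover $P(\mu)$ of $L(\mu)$ satisfies
\begin{equation}\label{bgg}(P(\mu):Z(\nu))=[Z(\nu):L(\mu)].\end{equation}

The module $Z(\lambda)$ is free of rank one over the local Frobenius algebra $\bu(\n^-)$. Hence it has a simple socle, whose lowest weight determines $\lambda$. Let $T(\lambda)$ be its injective hull. If $\nu$ is a maximal shifted weight of $T(\lambda)$, then $Z(\nu)$ embeds in $T(\lambda)$, so $\nu=\lambda$. Thus $Z(\lambda)$ occurs once in $T(\lambda)$, and all other factors $Z(\mu)$ have $\mu<\lambda$. The $T(\lambda)$ are all the indecomposable projectives, they are self-dual, and $T(\lambda+p\eta)$ is a grading shift of $T(\lambda)$.

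\begin{lemma}\label{mult}
\emph{(1)} The module $Z(0)$ is simple and projective.

\emph{(2)} Let $P$ be projective, with a nondegenerate contravariant form. The multiplicity of $T(\lambda)$ as a summand of $P$ is the rank of the form on the singular vectors of shifted weight $\lambda$.
\end{lemma}
\begin{proof}
(1) Write $\g=\g_{-1}\oplus\g_0\oplus\g_{1}$ as usual. Since $\theta_j-\theta_{j+1}=-1$ for $j\neq m$, we have $Z(0)=\wedge(\g_{-1})\otimes \mathrm{St}$, where $\mathrm{St}$ is a Steinberg module of $\g_0$. Every nonzero submodule contains $\wedge^{mn}(\g_{-1})\otimes\mathrm{St}$. By Kac's identity \cite{Kac}, applying generators of $\wedge^{mn}(\g_{-1})$ and then of $\wedge^{mn}(\g_{1})$ to the highest weight vector multiplies it by $\pm\prod(\theta+\rho,\alpha)$, the product over the positive odd roots. Each factor equals $1$, so $Z(0)$ is simple. All baby Verma modules have the same dimension, so \eqref{bgg} gives $P(0)=Z(0)$.

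(2) The rank in question is that of the composition pairing
\[\Hom(P,Z(\lambda)^\vee)\times\Hom(Z(\lambda),P)\to\Hom(Z(\lambda),Z(\lambda)^\vee)=\kappa,\]
which is additive in $P$. It is $1$ for $P=T(\lambda)$. Suppose it is nonzero for $P=T(\mu)$. Extending and lifting the two maps gives $T(\lambda)\to T(\mu)\to T(\lambda)$, nonzero on the highest weight space. This composite is not nilpotent, hence is invertible, and $\mu=\lambda$.
\end{proof}

The element $\Omega=\sum_{j,k}\sigma_ke_{jk}\otimes e_{kj}$ acts on $M\otimes V$ by a $\g$-endomorphism, which is self-adjoint for a product form. Let $u\in M$ be a singular vector of parity $\bar u$ with $e_{jj}u=\mu_ju$, and put
\[\xi_j=\sigma_j^{\bar u}\,u\otimes e_j,\qquad c_j=\sigma_j\mu_j-\sum_{k<j}\sigma_k .\]
Direct computation gives
\begin{equation}\label{omega}
e_{kl}\xi_j=\delta_{lj}\xi_k\quad(k<l),\qquad
\Omega\xi_j=c_j\xi_j+\sum_{k<j}\sigma_ke_{jk}\xi_k .
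\end{equation}
If $u$ has shifted weight $\lambda$, then $c_j=\sigma_j(\lambda_j+1)$. So $Z(\lambda)\otimes V$ is filtered by the $Z(\lambda+\ve_j)$, and $\Omega$ acts on the $j$th factor by $\sigma_j(\lambda_j+1)$. For $i\in\Z/p$, let $\mathcal F_iM$ be the generalized $i$-eigenspace of $\Omega$ on $M\otimes V$. For a \emph{word} $\bi=(i_1,\dots,i_d)\in(\Z/p)^d$, put $\mathcal F_\bi=\mathcal F_{i_d}\cdots\mathcal F_{i_1}$. These functors preserve projectives.

\subsection{The tensor space and its canonical basis}
Let $\T$ be the $\mathbb Q(q)$-space with basis $v_\lambda$, $\lambda\in X$. For $i\in\Z/p$, put
\[h_i(k,\lambda)=\delta_{i,\sigma_k(\lambda_k+1)}-\delta_{i,\sigma_k\lambda_k},\]
where the subscripts of $\delta$ are read modulo $p$. The algebra $U=U_q(\widehat{\mathfrak{sl}}_p)$ acts on $\T$ by $K_iv_\lambda=q^{\sum_kh_i(k,\lambda)}v_\lambda$ and
\[F_iv_\lambda=\sum_{j:\ \sigma_j(\lambda_j+1)\equiv i}q^{\sum_{k<j}h_i(k,\lambda)}v_{\lambda+\ve_j},\qquad
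E_iv_\lambda=\sum_{j:\ \sigma_j\lambda_j\equiv i}q^{-\sum_{k>j}h_i(k,\lambda)}v_{\lambda-\ve_j}.\]
In the conventions of \cite{Ka2}, this is the tensor product $V(\varpi_1)^{\otimes m}\otimes V(\varpi_{p-1})^{\otimes n}$ of affinized level zero fundamental modules, and $v_0$ is the product of their extremal vectors. The operators $z_j:v_\lambda\mapsto v_{\lambda+p\ve_j}$ commute with all $E_i$ and $F_i$. Let $\T'$ be the subspace generated by $v_0$ under $U$ and the $z_j^{\pm1}$. Let $\bB$ be the canonical basis of $U^-$. By a \emph{Schur product} we mean the product of a Laurent Schur polynomial in $z_1,\dots,z_m$ and one in $z_{m+1},\dots,z_K$.

\begin{theorem}[Kashiwara, Nakajima, Beck--Nakajima]\label{KBN}
\emph{(1)} There is a unique involution $\iota$ of $\T'$, semilinear for $q\mapsto q^{-1}$, which fixes $v_0$ and commutes with all $E_i,F_i,z_j$. For each $\lambda\in X$ there is a unique $\iota$-invariant vector
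\[G(\lambda)=\sum_\mu g_{\mu\lambda}(q)v_\mu\in\T'\qquad\text{with}\qquad g_{\mu\lambda}(q)\in\delta_{\mu\lambda}+q\mathbb Q[q].\]

\emph{(2)} The nonzero vectors $bv_0$, $b\in\bB$, are pairwise distinct. Each has the form $f(z)G(\beta)$ with $f$ a Schur product and $\beta\in X$.
\end{theorem}

Part (1) is \cite[\S8]{Ka2}. For (2), the nonzero images of $\bB$ belong to the global basis of the extremal weight module $V(m\varpi_1+n\varpi_{p-1})$ by \cite[\S8]{Ka1}. The embedding of this module in $\T'$ and the image of its global basis are described in \cite{Na} and \cite[\S4]{BN}.

By uniqueness, $z^\eta G(\lambda)=G(\lambda+p\eta)$. The \emph{support} of a vector of $\T$ is the set of $\mu$ for which $v_\mu$ occurs in it.

\begin{lemma}\label{tri}
We have $g_{\lambda\lambda}=1$, and $g_{\mu\lambda}\neq0$ implies $\mu\leq\lambda$.
\end{lemma}
\begin{proof}
Complete $\T$ by allowing infinite sums whose support is bounded above by finitely many weights. The quasi-$R$-matrix \cite[4.1, 27.3]{Lu2} gives a semilinear map $\iota'$ of the completion commuting with all $E_i,F_i,z_j$. For our coproduct its terms apply $E$'s to earlier tensor factors and $F$'s to later ones. Hence $\iota'(v_\lambda)$ is $v_\lambda$ plus lower terms.

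The basis vectors with the same $K_i$-eigenvalues as $v_0$ are the $v_{p\eta}$. Thus $\iota'(v_0)=\phi(z)v_0$, where $\phi$ is a power series in the $z_{j+1}/z_j$ with constant term $1$. Then $\phi^{-1}\iota'$ restricts to $\iota$ on $\T'$. It follows that $g_{\mu\lambda}(q)=g_{\mu\lambda}(q^{-1})$ whenever $\mu$ is maximal in the support of $G(\lambda)$. This forces $\mu=\lambda$ and $g_{\lambda\lambda}=1$.
\end{proof}

We write $w|_1$ for specialization at $q=1$. The group $S_m\times S_n$ acts on the specialized space by permuting the coordinates of $\lambda$. It fixes $v_0$ and commutes with the $F_i$. Call $\lambda$ \emph{symmetric} if $G(\lambda)|_1$ is invariant. A symmetric weight is dominant, by Lemma \ref{tri}.

Let $\bB_0=\{b\in\bB\mid bv_0\neq0\}$. If $bv_0=f(z)G(\beta)$ and $\eta$ is the highest weight of $f$, put $\tp(b)=\beta+p\eta$. By Lemma \ref{tri}, this is the largest weight in the support of $bv_0$, and its coefficient is $1$.

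\begin{lemma}\label{top}
In this notation $\beta$ is symmetric and $\tp(b)$ is dominant. The map $\tp$ is injective on $\bB_0$. If $\tp(b)$ is symmetric, then $bv_0=G(\tp(b))$.
\end{lemma}
\begin{proof}
Both $bv_0|_1$ and $f$ are invariant, and the specialized space is free over $\mathbb Q[z^{\pm1}]$. This gives the first sentence. Suppose that $\beta+p\eta=\beta'+p\eta'$, with $\beta'$ symmetric and $\eta'$ dominant. Then $G(\beta')=z^{\eta-\eta'}G(\beta)$, so the monomial $z^{\eta-\eta'}$ is invariant. Hence the Schur product with highest weight $\eta'$ is $f'=z^{\eta'-\eta}f$, and $f'G(\beta')=fG(\beta)$. Injectivity now follows from Theorem \ref{KBN}(2). The last assertion is the case $\eta'=0$.
\end{proof}

For a projective module $P$, put $[P]=\sum_\mu(P:Z(\mu))v_\mu$. With $F_\bi=F_{i_d}\cdots F_{i_1}$, the filtration of $Z(\lambda)\otimes V$ gives
\begin{equation}\label{class}[\mathcal F_\bi Z(0)]=F_\bi v_0|_1.\end{equation}

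\subsection{Quiver Hecke algebras}
Let $R_d$ be the quiver Hecke algebra over $\Z$, on $d$ strands, of the cyclic quiver with vertex set $\Z/p$ \cite{KL,Ro1}. We use the signs of \cite{BK}. Its generators are idempotents $e(\bi)$ for words $\bi$ of length $d$, elements $y_1,\dots,y_d$ of degree $2$, and $\psi_1,\dots,\psi_{d-1}$. The degree of $\psi_ae(\bi)$ is $-2$ if $i_a=i_{a+1}$, is $1$ if $i_a=i_{a+1}\pm1$, and is $0$ otherwise. In these three cases $\psi_a^2e(\bi)$ is $0$, $\pm(y_a-y_{a+1})e(\bi)$ and $e(\bi)$ respectively. There is an anti-involution $*$ fixing the generators. The intertwiners
\[\varphi_ae(\bi)=\begin{cases}(\psi_a(y_a-y_{a+1})+1)e(\bi),&i_a=i_{a+1},\\ \psi_ae(\bi),&i_a\neq i_{a+1},\end{cases}\]
satisfy the braid relations and permute the $y$'s and the $e(\bi)$'s. Moreover $\varphi_a^2e(\bi)=e(\bi)$ if $i_a=i_{a+1}$; see \cite[\S1.3]{KKK}.

Let $H_d$ be the degenerate affine Hecke algebra over $\kappa$. Its generators are the simple transpositions $s_a$ and commuting elements $X_a$, with $X_{a+1}=s_aX_as_a+s_a$. We need two further results.

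\begin{theorem}[Brundan--Kleshchev \cite{BK}, Rouquier \cite{Ro1}]\label{BKR}
A finite dimensional $H_d$-module on which the $X_a$ have eigenvalues in $\F_p$ is naturally an $R_d\otimes\kappa$-module, and the two algebras have the same image in its endomorphism ring. Here $e(\bi)$ projects onto the generalized eigenspace of type $\bi$, and $y_ae(\bi)=(X_a-i_a)e(\bi)$. Also $\psi_ae(\bi)=(s_a+A)A'e(\bi)$, for power series $A,A'$ in $y_a,y_{a+1}$ depending only on $a$ and $\bi$.
\end{theorem}

\begin{theorem}[Varagnolo--Vasserot \cite{VV}, Rouquier \cite{Ro2}]\label{VVR}
The self-dual simple graded modules of the algebras $R_d\otimes\C$ can be labelled $D_b$, $b\in\bB$, so that $F_\bi=\sum_b\dim_q(e(\bi)D_b)\,b$ for all words $\bi$. Their graded characters are linearly independent.
\end{theorem}

\section{The character formula}

Our main result is the following.

\begin{theorem}\label{main}
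There is an integer $p_0(m,n)$ such that, for all primes $p>p_0(m,n)$ and all $\lambda,\mu\in X$,
\[(T(\lambda):Z(\mu))=g_{\mu\lambda}(1).\]
Equivalently, $[T(\lambda)]=G(\lambda)|_1$.
\end{theorem}

We introduce an integral form in Subsection 3.1 and relate it to $\g$ in Subsection 3.2. Subsection 3.3 compares its ranks in characteristics $0$ and $p$. The proof is completed in Subsections 3.4 and 3.5.

\subsection{Standard modules}
Fix $\lambda\in\N^K$ and put $d=|\lambda|$. A \emph{path} of shape $\lambda$ is a sequence $t=(t_1,\dots,t_d)$ in which each label $j\in\{1,\dots,K\}$ occurs $\lambda_j$ times. Its word $\bi(t)$ is obtained by replacing the successive occurrences of $j$ by $\sigma_j,2\sigma_j,3\sigma_j,\dots$ modulo $p$. We say that the label $t_a$ \emph{takes} the letter $i_a$ of $\bi(t)$. Put
\[\deg t=\sum_{a=1}^d\ \sum_{k<t_a}h_{i_a}(k,\ \ve_{t_1}+\dots+\ve_{t_{a-1}}).\]
By the definition of $F_i$,
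\begin{equation}\label{paths}F_\bi v_0=\sum_{t:\ \bi(t)=\bi}q^{\deg t}\,v_{\operatorname{shape}(t)}.\end{equation}
Let $t^0$ be the weakly decreasing path of shape $\lambda$, and let $w_t\in S_d$ be the shortest permutation carrying $t^0$ to $t$.

Let $\Lambda=\Z[x_1,\dots,x_K]$, with $\deg x_j=2$, and let $\Lambda'$ be obtained from it by inverting all $x_j-x_k$, $j\ne k$. The subalgebra $R_\lambda=R_{\lambda_K}\otimes\dots\otimes R_{\lambda_1}$ of $R_d$ has a homomorphism $\chi$ to $\Lambda$ with
\[\chi(e(\bi))=\delta_{\bi,\bi(t^0)},\qquad\chi(y_a)=x_{t^0_a},\qquad\chi(\psi_a)=0.\]
Let $M(\lambda)=R_d\otimes_{R_\lambda}\Lambda$, with its generator $\one$ placed in degree $\deg t^0$. It is $\Lambda$-free with basis $\psi_{w_t}\one$, for any choice of reduced expressions.

\begin{lemma}\label{std}
\emph{(1)} The vector $\psi_{w_t}\one$ lies in $e(\bi(t))M(\lambda)$ and has degree $\deg t$.

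\emph{(2)} The module $M(\lambda)\otimes\Lambda'$ has a basis $[t]$ with $[t^0]=\one$, $e(\bi(t))[t]=[t]$ and $y_a[t]=x_{t_a}[t]$. If $t_a=t_{a+1}$, then $\psi_a[t]=0$. If $j=t_a\neq k=t_{a+1}$ and $\bi=\bi(t)$, then
\[\psi_a[t]=\begin{cases}\pm(x_j-x_k)^{-1}([s_at]-[t]),&i_{a+1}=i_a,\\ \pm(x_j-x_k)[s_at],&i_{a+1}=i_a+1,\\ \pm[s_at],&\text{otherwise}.\end{cases}\]
\end{lemma}
\begin{proof}
(1) Suppose $t_a>t_{a+1}$. Passing from $t$ to $s_at$ changes just one term of $\deg t$. The change is $\delta_{i_a,i_{a+1}+1}+\delta_{i_a,i_{a+1}-1}-2\delta_{i_a,i_{a+1}}$, which is the degree of $\psi_ae(\bi(t))$. Now use induction on the length of $w_t$.

(2) The vectors $\varphi_{w_t}\one$ are triangular with respect to the $\psi_{w_t}\one$, with diagonal entries invertible in $\Lambda'$. So they form a basis, and they have the stated eigenvalues. Divide $\varphi_{w_t}\one$ by one factor $x_j-x_k$ for each inversion of $w_t$ in which a letter $i$ of $t^0$, labelled $j$, passes a later letter $i+1$, labelled $k$. Call the result $[t]$. The formulas for $j>k$ then hold by construction, and those for $j<k$ follow from the value of $\varphi_a^2$.

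If $t_a=t_{a+1}$, then $i_a\neq i_{a+1}$. Thus $\psi_a[t]$ has the same $y$-eigenvalues as $[t]$, but a different word. Since a path determines its word, this vector is zero.
\end{proof}

Put
\[\gamma_\lambda=\prod_{k<j}(x_j-x_k)^{n_{jk}},\qquad n_{jk}=\sum_{a=1}^{\lambda_j}h_{\sigma_ja}(k,0).\]
Any $p$ consecutive terms of the last sum add up to zero, and one checks that $n_{jk}\in\{0,1\}$. Also $\deg\gamma_\lambda=2\deg t^0$. Define $\ell:M(\lambda)\to\Lambda'$ by
\[\ell(w)=\gamma_\lambda\cdot(\text{coefficient of $[t^0]$ in $w$}).\]
Lemma \ref{std} shows that $\ell(hw)=\chi(h)\ell(w)$ for $h\in R_\lambda$. Hence
\[\langle h\one,w\rangle=\ell(h^*w)\qquad(h\in R_d)\]
is a well defined contravariant form of degree $0$ on $M(\lambda)$.

Suppose that $\F$ is a field over which $\ell$ takes values in $\F[x_1,\dots,x_K]$. Setting all $x_j=0$ gives a finite dimensional graded module $M_\F(\lambda)$ with an $\F$-valued form. Let $N_\F(\lambda)$ be its quotient by the right radical, which is the largest submodule on which $\ell$ vanishes. Thus $\dim e(\bi)N_\F(\lambda)$ is the rank over $\F$ of the Gram matrix of $e(\bi)M(\lambda)$ at $x=0$.

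\begin{lemma}\label{zero}
The coefficients of $bv_0$ lie in $\N[q]$ for all $b\in\bB$. If $N_\C(\lambda)$ is defined, then $[N_\C(\lambda):D_b]$ is at most the constant term of the coefficient of $v_\lambda$ in $bv_0$.
\end{lemma}
\begin{proof}
By \eqref{paths}, Lemma \ref{std}(1) and Theorem \ref{VVR}, the coefficient of $v_\lambda$ in $bv_0$ is the graded multiplicity of $D_b$ in $M_\C(\lambda)$. This module makes sense whether or not $\ell$ is polynomial. By Theorem \ref{KBN}(2), no negative power of $q$ occurs. So the composition factors of $M_\C(\lambda)$ are the $D_b$ shifted by nonnegative degrees. The module $N_\C(\lambda)$ is a quotient of $M_\C(\lambda)$ and, through the form, a submodule of its graded dual. Hence all its composition factors are unshifted.
\end{proof}

\subsection{Singular vectors}
The next result holds for every odd $p$.

\begin{proposition}\label{sing}
Let $\lambda\in\N^K$. Over $\kappa$, the functional $\ell$ takes values in $\kappa[x_1,\dots,x_K]$. For each word $\bi$ of length $d=|\lambda|$, the multiplicity of $T(\lambda)$ in $\mathcal F_\bi Z(0)$ is $\dim e(\bi)N_\kappa(\lambda)$.
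\end{proposition}
\begin{proof}
Let $S=\kappa[[x_1,\dots,x_K]]$, with maximal ideal $\mathfrak m$ and fraction field $Q$. Let $Z_S$ be the deformed baby Verma module. It is free over $\bu(\n^-)\otimes S$ on a singular vector $u_0$ with $e_{jj}u_0=(\theta_j+\sigma_jx_j)u_0$. Its contravariant form, normalized by $\langle u_0,u_0\rangle=1$, is unimodular by Lemma \ref{mult}(1).

The algebra $H_d$ acts on $P=Z_S\otimes V^{\otimes d}$. Here $s_a$ is the signed flip of two copies of $V$, and $X_a$ is $\Omega$ acting on $(Z_S\otimes V^{\otimes(a-1)})\otimes V$. These operators are self-adjoint and commute with $\g$. Moreover $e(\bi)(P/\mathfrak mP)=\mathcal F_\bi Z(0)$. Let $W\subset P$ be the $H_d$-module of singular vectors of shifted weight $\lambda$.

\smallskip
\emph{Step 1: the module $W$.} Let $\pi:P\to S\otimes V^{\otimes d}$ take the coefficient of $u_0$. It commutes with $S_d$ and, up to signs, with $\n^-$. The form identifies the singular vectors of $P$ with the dual of $P/\n^-P$, and $P$ is free over $\bu(\n^-)\otimes S$ on $u_0\otimes V^{\otimes d}$. Hence $\pi$ maps $W$ isomorphically onto $S\otimes(V^{\otimes d})_\lambda$. The same holds after base change to $\kappa$ or to $Q$. In particular, the rank of $W$ is the number of paths of shape $\lambda$.

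\smallskip
\emph{Step 2: a norm formula.} Work over $Q$. Let $u\in Z_Q\otimes V^{\otimes a}$ be singular of shifted weight $\mu$, with $\langle u,u\rangle\neq0$. Then \eqref{omega} holds with the pairwise distinct scalars $c_j=\sigma_j(\mu_j+1)+x_j$. So $\Omega$ is diagonalizable on the submodule generated by $\xi_1,\dots,\xi_j$, with eigenvalues among $c_1,\dots,c_j$. The projection $\xi_j'$ of $\xi_j$ to the $c_j$-eigenspace is singular. Put
\[g_j(\zeta)=\langle\xi_j,(\zeta-\Omega)^{-1}\xi_j\rangle/\langle u,u\rangle.\]
Pair $(\zeta-\Omega)\xi_j$ with $(\zeta-\Omega)^{-1}\xi_j$. Using \eqref{omega} and contravariance, we get $(\zeta-c_j)g_j=1+\sum_{k<j}\sigma_kg_k$. By induction,
\[g_j(\zeta)=\frac1{\zeta-c_j}\prod_{k<j}\frac{\zeta-c_k+\sigma_k}{\zeta-c_k}.\]
The residue at $c_j$ equals $\langle\xi_j',\xi_j'\rangle/\langle u,u\rangle$, and it is also the coefficient of $\xi_j$ in $\xi_j'$. Rescaling $\xi'_j$, we obtain a singular vector
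\[u'=u\otimes e_j+\sum_{k<j}f_ku\otimes e_k,\qquad \frac{\langle u',u'\rangle}{\langle u,u\rangle}=\prod_{k<j}\frac{c_j-c_k}{c_j-c_k+\sigma_k},\]
where $f_k\in\bu(\n^-)\otimes Q$ has weight $\ve_j-\ve_k$. If $i\equiv\sigma_j(\mu_j+1)$, the last product is a unit of $S$ times $\prod_{k<j}(x_j-x_k)^{h_i(k,\mu)}$.

\smallskip
\emph{Step 3: a cyclic vector.} Start with $u_0$ and apply Step 2 with $j=t^0_1,\dots,t^0_d$ in turn. We get a singular vector $w^0$ such that $\langle w^0,w^0\rangle$ is a unit times $\gamma_\lambda$, and
\[X_aw^0=(i_a+x_{t^0_a})w^0,\qquad\text{where }\bi=\bi(t^0).\]
At each stage $\pi(u)$ involves only vectors $e_l$ with $l\geq j$. So $f_k\pi(u)=0$ for $k<j$, by weights. It follows that
\[\pi(w^0)=e_K^{\otimes\lambda_K}\otimes\dots\otimes e_1^{\otimes\lambda_1}.\]
By Step 1, the vector $w^0$ lies in $W$ and generates it over $S[S_d]$. Also $s_aw^0=\pm w^0$ whenever $t^0_a=t^0_{a+1}$.

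\smallskip
\emph{Step 4: comparison.} Theorem \ref{BKR}, applied to all $W/\mathfrak m^lW$, makes $W$ an $R_d\otimes S$-module generated by $w^0$. If $t^0_a=t^0_{a+1}$, then $\psi_aw^0$ is a multiple of $w^0$ and has a different word, so it is zero. Thus $R_\lambda$ acts on $w^0$ through $\chi$. We get a surjection $M(\lambda)\otimes S\to W$ with $\one\mapsto w^0$. It is an isomorphism, since the ranks agree.

Over $Q$, the vectors $[t]$ are eigenvectors of the self-adjoint operators $X_a$, with distinct systems of eigenvalues. So they are orthogonal, and the $S$-valued functional $\langle w^0,-\rangle$ on $W$ is a unit times $\ell$. An element of $\kappa\otimes\Lambda'$ that lies in $S$ is a polynomial. This proves the first assertion.

Finally, $w^0$ generates $W$ and the generators of $H_d$ are self-adjoint. So the radical of the form on $W/\mathfrak mW$ is the largest $H_d$-submodule on which $\ell$ vanishes. Submodules for $H_d$ and for $R_d$ are the same. Hence the quotient by the radical is $N_\kappa(\lambda)$. The projections $e(\bi)$ are self-adjoint, and Lemma \ref{mult}(2) gives the second assertion.
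\end{proof}

\subsection{Words with few runs}
A \emph{run} is a word of length less than $p$ of the form $(i,i+1,i+2,\dots)$ or $(i,i-1,i-2,\dots)$. An \emph{$r$-word} is a concatenation of at most $r$ runs. The length of an $r$-word may grow with $p$, but the next lemma shows that its Gram matrices do not become more complicated.

\begin{lemma}\label{finite}
For each $r$ there is a finite set $\Phi_r$ of matrices over $\Lambda'$, depending only on $K$ and $r$, with the following property. For every $p$, every $\lambda$ and every $r$-word $\bi$, the Gram matrix of $e(\bi)M(\lambda)$ in the basis $\psi_{w_t}\one$ belongs to $\Phi_r$, for a suitable choice of reduced expressions.
\end{lemma}
\begin{proof}
In any path, the letters of a given run taken by a given label form an interval of that run. Indeed, the label takes consecutive residues in a fixed direction, and the run omits at least one residue and repeats none. The first letter of this interval is determined by the earlier part of the path. So the labelling of the run is determined by the earlier part of the path and the set of labels that occur in the run. Hence an $r$-word has at most $2^{Kr}$ paths. Each of them divides the word into at most $Kr$ \emph{blocks}, each block being a run with a constant label.

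The permutation $w_t$ permutes these blocks. So it has a reduced expression that is a product of at most $(Kr)^2$ interchanges of two adjacent blocks. Use this expression for $\psi_{w_t}$. All intermediate words are $Kr$-words, so each has at most $2^{K^2r}$ paths. The entries of the Gram matrix are the values $\ell(\psi_{w_t}^*\psi_{w_{t'}}\one)$, and there are finitely many possibilities for $\gamma_\lambda$. It therefore suffices to prove the following.

\smallskip
\noindent\textbf{Claim.} \emph{Let $\Psi$ be the product of the $\psi_a$ that interchanges two adjacent runs $B$ and $B'$ of a word, $B$ being on the left. Every matrix entry of $\Psi$ in the basis $[t]$ is either zero or, up to sign, a product of at most $4K+2$ factors $(x_j-x_k)^{\pm1}$.}

\smallskip
Each strand of $B$ crosses each strand of $B'$ once. Compute $\Psi[t]$ by Lemma \ref{std}(2). At a crossing of different residues, the labels travel along the strands. At a crossing of equal residues, the two labels are distinct and there are two terms: the strands either keep their labels or exchange them. Each strand has at most one crossing of this second kind. So the initial and final paths determine all the choices, and a matrix entry is zero or a single product.

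Up to sign, this product has two kinds of factors. There is a factor $(x_j-x_k)^{-1}$ for each residue $i$ lying in both $B$ and $B'$. There is a factor $x_{j'}-x_{k'}$ for each residue $i$ with $i\in B$ and $i+1\in B'$. In both cases the subscripts are the labels of the two strands at the moment they cross.

Call $i$ \emph{regular} if $i$ and $i+1$ both lie in both runs, and the path $t$ gives them the same label $j$ in $B$ and the same label $k$ in $B'$. Then these four strands only ever carry the labels $j$ and $k$. In a nonzero entry, the two factors attached to a regular $i$ are therefore $\pm(x_j-x_k)^{-1}$ and $\pm(x_j-x_k)$, and they cancel.

The path $t$ divides each of $B$ and $B'$ into at most $K$ intervals with constant label. So at most $2K+1$ residues are not regular and contribute a factor. Each contributes at most two factors, which proves the claim.
\end{proof}

\begin{proposition}\label{rank}
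For each $r$ there is an integer $p_1(K,r)$ such that the following holds for $p>p_1(K,r)$. If $\lambda\in\N^K$ and $|\lambda|\leq rp$, then $N_\C(\lambda)$ is defined. For each $r$-word $\bi$ of length $|\lambda|$, the multiplicity of $T(\lambda)$ in $\mathcal F_\bi Z(0)$ equals $\dim e(\bi)N_\C(\lambda)$.
\end{proposition}
\begin{proof}
The word $\bi(t^0)$ is a $(K+2r)$-word. The functional $\ell$ vanishes on $e(\bi)M(\lambda)$ for $\bi\neq\bi(t^0)$. Its values on the basis of $e(\bi(t^0))M(\lambda)$ are entries of a matrix in $\Phi_{K+2r}$. By Proposition \ref{sing}, they become polynomials modulo $p$. A fixed element of $\Lambda'\setminus\Lambda$ becomes a polynomial modulo only finitely many primes. Since $\Phi_{K+2r}$ is finite, $\ell$ takes values in $\Lambda$ once $p$ exceeds a bound depending on $K$ and $r$.

The Gram matrix of $e(\bi)M(\lambda)$ at $x=0$ is now an integer matrix from a finite set depending only on $K$ and $r$. After increasing the bound, its ranks over $\kappa$ and $\C$ agree. Apply Proposition \ref{sing}.
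\end{proof}

\subsection{Words with a prescribed highest term}

\begin{lemma}\label{word}
For each $D$ there is an integer $r(K,D)$ with the following property. Let $p\geq n+3$, and let $\mu\in\N^K$ be dominant, with $\mu_m\geq n$ and $|\mu|\leq Dp$. Then there is an $r(K,D)$-word $\bi$ such that $\mu$ is the largest weight in the support of $F_\bi v_0|_1$.
\end{lemma}
\begin{proof}
For $0\le a-a'<p$, let $I^{\pm}(a',a)$ be the run $(\pm(a'+1),\dots,\pm a)$. Choose $0\leq c\leq n$ with $1+c\not\equiv-\mu_j$ for all $j>m$. Since $p\geq n+3$, we also have $1+c\not\equiv0,-1$. The word $\bi$ consists of three parts, in this order.
\begin{enumerate}
\item[(i)] The run $I^+(0,c)$, repeated $m$ times.
\item[(ii)] Cut the interval $[0,\mu_{m+1}]$ at the $\mu_j$ with $j>m$ and at the integers congruent to $0$ or $1$ modulo $p$. For each piece $[a',a]$, from left to right, write $I^-(a',a)$ once for each $j>m$ with $\mu_j\geq a$. This part is empty if $n=0$.
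\item[(iii)] Cut $[c,\mu_1]$ at the $\mu_j$ with $j\leq m$ and at the integers congruent to $0$ or $1$ modulo $p$. For each piece $[a',a]$, from left to right, write $I^+(a',a)$ once for each $j\leq m$ with $\mu_j\geq a$.
\end{enumerate}
The number of runs is bounded in terms of $K$ and $D$. Giving each run to the corresponding label $j$ defines a path $t^*$ of shape $\mu$. By \eqref{paths}, it remains to show that every path $t$ with word $\bi$ has shape $\nu\leq\mu$.

In a stretch $I^\pm(a',a)^e$, one label takes at most $a-a'$ letters, because some residue is missing. Hence
\begin{equation}\label{count}
\text{$l$ labels take at most $\min(l,e)(a-a')$ letters of $I^\pm(a',a)^e$.}
\end{equation}
The letter $-1$ does not occur in (i), so no label $j>m$ takes a letter there. Thus each label $j\leq m$ takes exactly $c$ letters of (i).

Next we show that no label $j\leq m$ takes a letter in (ii). To an initial segment of a path, of shape $\tau$, attach the element
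\[\sum_{j\leq m}\mathsf e_{1+\tau_j}-\sum_{j>m}\mathsf e_{-\tau_j}\]
of the free abelian group with basis $\mathsf e_i$, $i\in\Z/p$. Taking a letter $i$ adds $\mathsf e_{i+1}-\mathsf e_i$, whichever label takes it. So this element depends only on the word. After each run of (ii), the coefficient of $\mathsf e_{1+c}$ is $m$, as one sees from $t^*$ and the choice of $c$. Hence in $t$ we have $\tau_j\equiv c$ for all $j\leq m$ at these moments. Since a run has fewer than $p$ letters, none of these $\tau_j$ changes during (ii).

Now \eqref{count}, applied to (iii), gives $\nu_1+\dots+\nu_l\leq\mu_1+\dots+\mu_l$ for $l\leq m$. For $l>m$, it shows that the labels $m+1,\dots,l$ take at most $\mu_{m+1}+\dots+\mu_l$ letters of (ii). The remaining letters of (ii) go to labels larger than $l$. Therefore $\nu_{l+1}+\dots+\nu_K\geq\mu_{l+1}+\dots+\mu_K$. As $|\nu|=|\mu|$, we conclude that $\nu\leq\mu$.
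\end{proof}

\subsection{Proof of Theorem \ref{main}}
Put
\[C=K(K+1),\qquad L=KC+1,\qquad D=K(C+L),\qquad r=\max(D,r(K,D)).\]
These numbers depend only on $K$. Assume that $p\geq n+3$ and $p>p_1(K,r)$.

\smallskip
\emph{Step 1: linear relations.} For a word $\bi$, put $c_b(\bi)=\dim e(\bi)D_b$. For $b\in\bB_0$ with $|\tp(b)|\leq Dp$, define the error term
\[\mathcal E_b=bv_0|_1-\sum_{\nu\in\N^K,\ |\nu|=|\tp(b)|}[N_\C(\nu):D_b]\,[T(\nu)].\]
By Lemma \ref{zero}, only weights $\nu$ in the support of $bv_0$ contribute. So $\mathcal E_b$ is supported on weights $\leq\tp(b)$.

Let $\bi$ be an $r$-word of length at most $Dp$. We compute $[\mathcal F_\bi Z(0)]$ in two ways: by \eqref{class} and Theorem \ref{VVR}, and by Proposition \ref{rank}. The modules $D_b$ with $b\notin\bB_0$ do not occur in any $N_\C(\nu)$, by Lemma \ref{zero}. Thus
\begin{equation}\label{rel}\sum_{b\in\bB_0}c_b(\bi)\,\mathcal E_b=0.\end{equation}

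Let $\mu$ be as in Lemma \ref{word}, and let $\bi$ be the word given there. We have $F_\bi v_0|_1=\sum_bc_b(\bi)\,bv_0|_1$, and no cancellation occurs in this sum, by Lemma \ref{zero}. So every $b\in\bB_0$ with $c_b(\bi)\neq0$ has $\tp(b)\leq\mu$, and equality holds for some $b$. By Lemma \ref{top}, this is the only element of $\bB_0$ with top $\mu$; call it $b_\mu$. Now \eqref{rel} gives
\begin{equation}\label{down}
\mathcal E_{b_\mu}\in\operatorname{span}_{\mathbb Q}\{\mathcal E_b\mid b\in\bB_0,\ \tp(b)<\mu\}.
\end{equation}

\smallskip
\emph{Step 2: a representative modulo $p$.} Both sides of the theorem are compatible with shifts by $pX$. So it suffices to prove it for one weight in each coset of $pX$. Fix a coset, and choose $\mu$ in it with
\[(K+1-j)p\leq\mu_j<(K+2-j)p\qquad(1\le j\le K).\]
Then $|\mu|\leq Cp$, and Lemma \ref{word} gives a word $\bi$ for $\mu$. The module $T(\mu)$ is a summand of $\mathcal F_\bi Z(0)$. So the support of $[T(\mu)]$ lies in the box $[0,Cp]^K$. The same holds for $b_\mu v_0$, because $b_\mu$ is a combination of words of length $|\mu|$.

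Write $b_\mu v_0=f(z)G(\beta)$. After moving a symmetric monomial from $f$ to $G(\beta)$, we may assume that $f$ is a polynomial divisible by no $z_j$. The smallest value of the $j$th coordinate on the support of $fG(\beta)$ is then the same as on that of $G(\beta)$, and the largest value is at least as large. Hence $G(\beta)$ is also supported in the box. In particular, $\beta\in[0,Cp]^K$. Also $\beta\equiv\mu$ modulo $p$, and $\beta$ is symmetric by Lemma \ref{top}.

Put $\lambda=\beta+Lp(1,\dots,1)$. This weight is symmetric, lies in the given coset, and has $|\lambda|\leq Dp$. By the above, every $\nu$ in the support of $G(\lambda)$ or of $[T(\lambda)]$ satisfies
\begin{equation}\label{near}\nu\leq\lambda,\qquad|\nu_j-\lambda_j|\leq Cp\quad\text{for all }j.\end{equation}
Lemma \ref{word} applies to $\lambda$, and Lemma \ref{top} gives $b_\lambda v_0=G(\lambda)$. By Lemma \ref{zero}, therefore,
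\begin{equation}\label{err}\mathcal E_{b_\lambda}=G(\lambda)|_1-e\,[T(\lambda)]\qquad\text{with }e\in\{0,1\}.\end{equation}

\smallskip
\emph{Step 3: the error vanishes.} Let $\nu$ satisfy \eqref{near}. We claim that $v_\nu$ does not occur in $\mathcal E_b$ for any $b\in\bB_0$ with $\tp(b)\leq\lambda$. This is clear unless $\tau=\tp(b)$ lies in the finite interval $\nu\leq\tau\leq\lambda$. On this interval we use induction.

The partial sums of $\tau$ lie between those of $\nu$ and $\lambda$, which differ by at most $KCp$. Hence
\[\tau_j\geq\lambda_j-KCp\geq p\qquad\text{for all }j.\]
Moreover $\tau$ is dominant by Lemma \ref{top}, and $|\tau|=|\lambda|\leq Dp$. So Lemma \ref{word} applies to $\tau$, and $b=b_\tau$. The claim for $b$ now follows from \eqref{down} and the induction hypothesis.

By \eqref{err}, every weight in the support of $\mathcal E_{b_\lambda}$ satisfies \eqref{near}. So the claim gives $\mathcal E_{b_\lambda}=0$. The coefficient of $v_\lambda$ in \eqref{err} shows that $e=1$. Thus $[T(\lambda)]=G(\lambda)|_1$, and Theorem \ref{main} is proved. \qed

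\section{Simple characters in type $\mathbf A$}

In this section $p>p_0(m,n)$. By \eqref{bgg}, the support of $[P(\mu)]$ has $\mu$ as its smallest element. So by Theorem \ref{main}, the support of $G(\lambda)|_1$ has a smallest element $\lambda^-$, and $T(\lambda)=P(\lambda^-)$. The map $\lambda\mapsto\lambda^-$ is a bijection of $X$. Denote its inverse by $\mu\mapsto\mu^+$.

\begin{corollary}\label{simple}
For all $\mu,\nu\in X$ we have $[Z(\nu):L(\mu)]=g_{\nu,\mu^+}(1)$. Let $(a_{\mu\nu})$ be the inverse of the unitriangular matrix $(g_{\nu,\mu^+}(1))_{\nu,\mu}$. Then
\[\ch L(\mu)=\Big(\sum_{\nu\leq\mu}a_{\mu\nu}\,e^{\theta+\nu}\Big)\prod_{\alpha\ \mathrm{even}}\frac{1-e^{-p\alpha}}{1-e^{-\alpha}}\prod_{\alpha\ \mathrm{odd}}(1+e^{-\alpha}),\]
where the products run over the positive roots. The graded Cartan numbers are
\[[T(\lambda):L(\mu)]=\sum_\nu g_{\nu\lambda}(1)\,g_{\nu,\mu^+}(1).\]
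\end{corollary}
\begin{proof}
Combine Theorem \ref{main}, \eqref{bgg} and the PBW formula for $\ch Z(\nu)$. Intervals in $X$ are finite, so each weight receives only finitely many contributions.
\end{proof}

\begin{corollary}
Corollary \ref{simple} gives the characters of all simple restricted supermodules of $\mathfrak{gl}(m|n)$, $\mathfrak{sl}(m|n)$ and, for $m=n$, $\mathfrak{psl}(n|n)$. In particular, it covers all basic classical Lie superalgebras of type $\mathbf A$.
\end{corollary}
\begin{proof}
The module $L(\mu)$ is generated over $\n^-$ by its highest weight vector, and this vector spans its space of singular vectors. As $\n^+$ acts nilpotently, $L(\mu)$ remains simple when the grading is forgotten and when it is restricted to $\mathfrak{sl}(m|n)$. Simple restricted supermodules are determined up to parity by their highest weights, and all restricted highest weights arise in this way. The simple modules of $\mathfrak{psl}(n|n)$ are those on which the identity matrix acts as zero.
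\end{proof}

\begin{corollary}
Suppose in addition that $p>p_0(m,0)$ and, if $n\geq1$, that $p>p_0(n,0)$. Then the characters of all simple $GL(m|n)$-supermodules are determined by the polynomials $g_{\mu\lambda}$.
\end{corollary}
\begin{proof}
Write a dominant weight as $\lambda+p\eta$, with $\eta$ dominant and $0\leq\lambda_j-\lambda_{j+1}<p$ for $j\neq m$. By Kujawa's theorem \cite{Ku2}, the simple supermodule of this highest weight is the tensor product of two factors. The first is the simple supermodule of highest weight $\lambda$, which restricts to $L(\lambda-\theta)$. The second is the Frobenius twist of the simple $GL_m\times GL_n$-module of highest weight $\eta$. The character of the first factor is given by Corollary \ref{simple}. That of the second is given by Steinberg's tensor product theorem and Corollary \ref{simple} for $(m,0)$ and $(n,0)$.
\end{proof}

\begin{remark}
\emph{Some hypothesis on $p$ is necessary, already for $n=0$, by \cite{Wi}. For every odd $p$, Proposition \ref{sing} still expresses the multiplicities of the $T(\lambda)$ in the modules $\mathcal F_\bi Z(0)$ as ranks modulo $p$ of explicit Gram matrices.}
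\end{remark}

\begin{thebibliography}{99}

\bibitem{AJS} H. H. Andersen, J. C. Jantzen, W. Soergel, Representations of quantum groups at a $p$th root of unity and of semisimple groups in characteristic $p$: independence of $p$, Ast\'erisque 220 (1994).

\bibitem{AST} H. H. Andersen, C. Stroppel, D. Tubbenhauer, Cellular structures using $U_q$-tilting modules, Pacific J. Math. 292 (2018), 21--59.

\bibitem{AS} T. Arakawa, T. Suzuki, Duality between $\mathfrak{sl}_n(\C)$ and the degenerate affine Hecke algebra, J. Algebra 209 (1998), 288--304.

\bibitem{BN} J. Beck, H. Nakajima, Crystal bases and two-sided cells of quantum affine algebras, Duke Math. J. 123 (2004), 335--402.

\bibitem{BT} G. Bellamy, U. Thiel, Highest weight theory for finite-dimensional graded algebras with triangular decomposition, Adv. Math. 330 (2018), 361--419.

\bibitem{Br} J. Brundan, Kazhdan--Lusztig polynomials and character formulae for the Lie superalgebra $\mathfrak{gl}(m|n)$, J. Amer. Math. Soc. 16 (2003), 185--231.

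\bibitem{BK} J. Brundan, A. Kleshchev, Blocks of cyclotomic Hecke algebras and Khovanov--Lauda algebras, Invent. Math. 178 (2009), 451--484.

\bibitem{BKW} J. Brundan, A. Kleshchev, W. Wang, Graded Specht modules, J. Reine Angew. Math. 655 (2011), 61--87.

\bibitem{BKu} J. Brundan, J. Kujawa, A new proof of the Mullineux conjecture, J. Algebraic Combin. 18 (2003), 13--39.

\bibitem{BLW} J. Brundan, I. Losev, B. Webster, Tensor product categorifications and the super Kazhdan--Lusztig conjecture, Int. Math. Res. Not. (2017), 6329--6410.

\bibitem{CLW} S.-J. Cheng, N. Lam, W. Wang, The Brundan--Kazhdan--Lusztig conjecture for general linear Lie superalgebras, Duke Math. J. 164 (2015), 617--695.

\bibitem{Dr} C. Drupieski, Cohomological finite generation for finite supergroup schemes, Adv. Math. 288 (2016), 1360--1432.

\bibitem{DK} C. Drupieski, J. Kujawa, A survey of support theories for Lie superalgebras and finite supergroup schemes, arXiv:2208.01496.

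\bibitem{Fi} P. Fiebig, An upper bound on the exceptional characteristics for Lusztig's character formula, J. Reine Angew. Math. 673 (2012), 1--31.

\bibitem{Ja} J. C. Jantzen, Representations of algebraic groups, second edition, Amer. Math. Soc., 2003.

\bibitem{Kac} V. Kac, Representations of classical Lie superalgebras, Lecture Notes in Math. 676, Springer, 1978, 597--626.

\bibitem{KKK} S.-J. Kang, M. Kashiwara, M. Kim, Symmetric quiver Hecke algebras and $R$-matrices of quantum affine algebras, Invent. Math. 211 (2018), 591--685.

\bibitem{Ka1} M. Kashiwara, Crystal bases of modified quantized enveloping algebra, Duke Math. J. 73 (1994), 383--413.

\bibitem{Ka2} M. Kashiwara, On level-zero representations of quantized affine algebras, Duke Math. J. 112 (2002), 117--175.

\bibitem{KL} M. Khovanov, A. Lauda, A diagrammatic approach to categorification of quantum groups I, Represent. Theory 13 (2009), 309--347.

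\bibitem{Ku1} J. Kujawa, Crystal structures arising from representations of $GL(m|n)$, Represent. Theory 10 (2006), 49--85.

\bibitem{Ku2} J. Kujawa, The Steinberg tensor product theorem for $GL(m|n)$, Contemp. Math. 413, Amer. Math. Soc., 2006, 123--132.

\bibitem{Liu} G. Liu, Support varieties and representations of tame basic classical Lie superalgebras, arXiv:1109.2770.

\bibitem{Lu1} G. Lusztig, Some problems in the representation theory of finite Chevalley groups, Proc. Sympos. Pure Math. 37, Amer. Math. Soc., 1980, 313--317.

\bibitem{Lu2} G. Lusztig, Introduction to quantum groups, Birkh\"auser, 1993.

\bibitem{Ma} R. Maksimau, Categorical representations and KLR algebras, Algebra Number Theory 12 (2018), 1887--1921.

\bibitem{Na} H. Nakajima, Extremal weight modules of quantum affine algebras, Adv. Stud. Pure Math. 40 (2004), 343--369.

\bibitem{RW} S. Riche, G. Williamson, Tilting modules and the $p$-canonical basis, Ast\'erisque 397 (2018).

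\bibitem{Ro1} R. Rouquier, 2-Kac--Moody algebras, arXiv:0812.5023.

\bibitem{Ro2} R. Rouquier, Quiver Hecke algebras and 2-Lie algebras, Algebra Colloq. 19 (2012), 359--410.

\bibitem{Se} V. Serganova, Kazhdan--Lusztig polynomials and character formula for the Lie superalgebra $\mathfrak{gl}(m|n)$, Selecta Math. 2 (1996), 607--651.

\bibitem{Sh} T. Shibata, Typical representations of admissible type I algebraic supergroups, arXiv:2610.23055.

\bibitem{VV} M. Varagnolo, E. Vasserot, Canonical bases and KLR-algebras, J. Reine Angew. Math. 659 (2011), 67--100.

\bibitem{WZ} W. Wang, L. Zhao, Representations of Lie superalgebras in prime characteristic I, Proc. Lond. Math. Soc. (3) 99 (2009), 145--167.

\bibitem{Wi} G. Williamson, Schubert calculus and torsion explosion, J. Amer. Math. Soc. 30 (2017), 1023--1046.

\bibitem{Z} C. Zhang, On the simple modules for the restricted Lie superalgebra $\mathfrak{sl}(n|1)$, J. Pure Appl. Algebra 213 (2009), 756--765.

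\end{thebibliography}
\end{document}
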